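\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Approximating Euclidean $k$-means within $11/4$ and $k$-median within $8/5$, via Balanced Neighbor Lists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial-time algorithms with approximation ratio $2.75+\eps$ for Euclidean $k$-means and $1.6+\eps$ for Euclidean $k$-median, in arbitrary dimension. Cohen-Addad, Esfandiari, Mirrokni, and Narayanan obtained $5.912$ and $2.406$, and the best ratios since then are $11/3+\eps$ and $1.71955$, due to Byrka et al.

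We follow the iterative rounding framework of Byrka et al., in which a fractional facility is closed when one of its neighbors opens. The new ingredient is the choice of neighbors, which takes their directions into account as well as their distances. We also show that the standard linear program has integrality gap at least $2$ for Euclidean $k$-means and at least $1.309$ for Euclidean $k$-median, even if slightly more than $k$ centers may be opened.
\end{abstract}

\section{Introduction}

An instance of Euclidean $k$-median or $k$-means consists of finite sets $\cD$ of \emph{clients} and $\cF$ of \emph{facilities} in Euclidean space, and an integer $k$. One opens at most $k$ facilities. Each client pays its distance to the nearest open facility in $k$-median, and the square of this distance in $k$-means. The total payment is to be minimized. We study the regime in which both $k$ and the dimension are part of the input. There it is NP-hard to beat the factors $1.07$ for $k$-median and $1.17$ for $k$-means. Under the Johnson Coverage Hypothesis these bounds rise to about $1.27$ and $1.73$~\cite{CK19,CKL22}.

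On the algorithmic side, the primal-dual algorithm of Ahmadian et al.~\cite{ANSW} achieves $2.633$ for $k$-median and $6.357$ for $k$-means. Cohen-Addad, Esfandiari, Mirrokni, and Narayanan~\cite{CEMN} lowered these ratios to $2.406$ and $5.912$ using nested quasi-independent sets. Both were then overtaken by algorithms for general metrics, with ratios $2+\eps$~\cite{CGLSS} and $5.83$~\cite{CCG25}. For Euclidean $k$-means, dual fitting went on to give $4+\eps$~\cite{CCG26} and $3+\ln 2+\eps$~\cite{Spectral}. Meanwhile, Byrka, Guo, Hu, Li, Wan, and Wang~\cite{B1} introduced an iterative rounding of the standard linear program (LP). Its refinement in~\cite{B2} gives the best ratios that we know of: $1.71955$ for Euclidean $k$-median and $11/3+\eps$ for Euclidean $k$-means.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, Euclidean $k$-means can be approximated in polynomial time within a factor $11/4+\eps$, and Euclidean $k$-median within a factor $8/5+\eps$.
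\end{theorem}

By the standard discretization (see~\cite[Section 2]{CEMN}), the same ratios hold when centers may be placed anywhere in the space. Theorem~\ref{thm:main} follows from a deterministic rounding of the LP that opens $k+O_\eps(1)$ facilities (Theorem~\ref{thm:pseudo}).

The ideal result would match the conditional hardness bounds $1.73$ and $1.27$. For $k$-median in general metrics, a recent preprint~\cite{OAI} reaches the hardness threshold $1+2/e$ by rounding the same LP with $O_\eps(1)$ extra facilities. We show that the Euclidean analogue is false for both objectives.

\begin{theorem}\label{thm:gap}
For every small $\eps>0$ there are Euclidean instances, with $k$ arbitrarily large, on which every random set $S\subseteq\cF$ with $\E|S|\le(1+\eps)k$ has expected cost at least $2-O(\eps)$ times the LP value for $k$-means, and at least $\frac{3+\sqrt5}{4}-O(\eps)$ times the LP value for $k$-median.
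\end{theorem}

So when a large constant number of extra centers is allowed, the integrality gap lies in $[2,\,2.75+\eps]$ for $k$-means and in $[1.309,\,1.6+\eps]$ for $k$-median. We do not determine these gaps, nor the approximation thresholds.

\subsection{Related Work}

The closest works are~\cite{B1,B2}. From~\cite{B1} we take the process of opening one facility and closing those that list it as a neighbor, the potential $P$ of Section~\ref{sec:prelim}, and the reduction of its analysis to an inequality over pairs of facilities. From~\cite{B2} we take the method of controlling the number of centers: split large operations, and bias the choice of operation so that an exponential of that number does not grow. Positive semidefinite kernels are also used in~\cite{B2} for Euclidean $k$-median. In both papers the neighbors of a facility are the nearest ones, while~\cite{OAI} samples them with probabilities that depend on distance.

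Our contributions are the neighbor rule and its geometric analysis, and a second potential that removes the need to first round the LP solution to a constant grid. Our last rounding step uses filtering and matching in the manner of~\cite{CGTS,CL12}. The proof of Theorem~\ref{thm:gap} uses a vertex-sampling argument of the kind developed for maximum cut~\cite{GGR,FS,BHHS}.

\subsection{Roadmap}

Section~\ref{sec:prelim} sets up the framework and Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:lmp} analyzes the rounding for $k$-means when the number of centers is bounded only in expectation. Section~\ref{sec:poly} enforces the bound, and Section~\ref{sec:median} treats $k$-median. Appendix~\ref{app:cert} lists the ten $3\times3$ matrices used in the geometric lemma, and Appendix~\ref{app:gap} proves Theorem~\ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $d$ for the distance, and $t^+=\max(t,0)$. Set
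\[
(z,\rho)=(2,\,11/4)\ \text{ for $k$-means},\qquad (z,\rho)=(1,\,8/5)\ \text{ for $k$-median}.
\]
Let $c(j,i)=d(j,i)^z$, $c(j,S)=\min_{i\in S}c(j,i)$, and $\cost(S)=\sum_{j\in\cD}c(j,S)$. The optimum with $k$ centers is $\OPT_k$.

\subsection{The LP relaxation}

The standard relaxation minimizes $\sum_{i,j}x_{ij}c(j,i)$ subject to
\[
\sum_i x_{ij}=1\quad(j\in\cD),\qquad 0\le x_{ij}\le y_i,\qquad \sum_i y_i\le k .
\]
Its value $\LP$ is at most $\OPT_k$. If $\LP=0$, the clients occupy at most $k$ facility locations and the problem is trivial, so we assume $\LP>0$.

Fix an optimal solution and let $L=|\cF|$. Place $\lceil Ly_i\rceil$ \emph{atoms} at each facility $i$, each representing mass $1/L$. The set $A^0$ of all atoms satisfies $L\le|A^0|\le(k+1)L$. Let $F_j^0$ consist of the $L$ atoms nearest to client $j$. Then
\begin{equation}\label{eq:init}
\sum_{j}\frac1L\sum_{i\in F^0_j}c(j,i)\le\LP .
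\end{equation}

\subsection{States and moves}

A \emph{state} is a pair $(S,A)$, where $S\subseteq\cF$ is a nonempty set of open facilities and $A\subseteq A^0$ is the set of surviving atoms. In the initial state, $A=A^0$ and $S$ is one arbitrary facility. For each client $j$, a state determines
\begin{gather*}
b_j=c(j,S),\qquad F_j=\{i\in F^0_j\cap A:\ \rho\, c(j,i)<b_j\},\\
m_j=\frac{|F_j|}{L},\qquad u_j=1-m_j,\qquad D_j=\frac1L\sum_{i\in F_j}c(j,i).
\end{gather*}
We will track the quantities
\[
P=\sum_j(\rho D_j+u_jb_j),\qquad Y=\sum_j\bigl(13D_j+(1-m_j^2)b_j\bigr),\qquad R=\sum_j(D_j+m_ju_j^2b_j),
\]
and the fractional number of centers $K=|S|+|A|/L$. We write $P_j$ and $Y_j$ for the summands of $P$ and $Y$. Note that $P_j$ is an average over $i\in F_j^0$, where the term of $i$ is $\min(\rho c(j,i),b_j)$ if $i\in A$ and $b_j$ otherwise. By~\eqref{eq:init}, the initial state has $P\le\rho\,\LP$. It also has $K\le k+2$. In every state, $Y\le 9P$.

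A \emph{move} $(h,Z)$ opens the facility of an atom $h\in A$ and deletes a set $Z\subseteq A$. We also allow $h=\bot$, which opens nothing, and put $c(j,\bot)=\infty$. No move can enlarge a set $F_j$.

\section{Technical Overview}\label{sec:overview}

\paragraph{Choosing neighbors.}
Each atom $i$ lists $L$ atoms, and is deleted when one of them opens. If a client $j$ loses $i$ because $h$ opens, its term in $P_j$ grows by at most $(c(j,h)-\rho c(j,i))^+$. Put the origin at $i$. Let $x$ be the position of $j$, and let $p$ be that of another atom of $F_j$. Listing the nearest atoms only guarantees $|h|\le|p|$. The whole list may then lie on the side of $i$ opposite to $j$, at distance $|x|+|p|$ from the client.

But in that case $p$ was itself a candidate, and it points in a different direction. We exploit this by drawing each entry from the distribution $\pi$ on unlisted atoms that minimizes $\E|q|^2+0.3|\E q|^2$. The second term rewards directions that cancel. The support of $\pi$ lies on a sphere with no candidate inside it. On a sphere, the squared distance to $x$ is an affine function. As a result, the expected loss is controlled by three vectors, $x$, $p$ and $\E q$, and one number, the probability that the loss is positive. The required bound then reduces to checking five $3\times3$ matrices for each objective.

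\paragraph{Bounding the number of centers.}
Under the natural weights on moves, $P$ does not increase on average, and neither does $K$. To control $K$ in the worst case we perturb these weights, which costs a small multiple of $P$. The potential $Y$ decreases at rate at least $R$, so adding $\eps Y$ to $P$ pays for the perturbation while $R>\eps\,\LP$. Once $R\le\eps\,\LP$, a crude rounding finishes at cost $P+O(R)$.

\section{LMP Approximation for Euclidean $k$-means}\label{sec:lmp}

\subsection{The algorithm and setup}\label{sec:lists}

Fix a state $(S,A)$. For each $i\in A$ we build an ordered list $N(i)$ of $\min(L,|A|)$ distinct atoms of $A$, which may include $i$. Its $t$-th entry is an atom $h$, not yet on this list, that minimizes
\begin{equation}\label{eq:rule}
\sum_{j:\ i\in F_j,\ |F_j|\ge t}\bigl(c(j,h)-\rho\,c(j,i)\bigr)^+ .
\end{equation}
For $i\in F_j$, let $N_j(i)$ be the first $|F_j|$ entries of $N(i)$.

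A \emph{move system} is a weighted family of moves of the following form.
\begin{itemize}
\item For each $h\in A$, the set $Z(h)=\{i:h\in N(i)\}$ is partitioned into one or more parts; an empty $Z(h)$ has one empty part. Each part $Z$ gives a move $(h,Z)$ of weight $1/L$.
\item Each $i\in A$ gives a move $(\bot,\{i\})$ of weight $1-|N(i)|/L$.
\end{itemize}
The moves that delete any given atom have total weight $1$. For a function $X$ of the state, let $\Delta X$ be its change under a move. Let $\partial X$ and $\partial^+X$ be the weighted sums of $\Delta X$ and of $(\Delta X)^+$ over the system.

\subsection{Main lemma}

\begin{lemma}\label{lem:main}
For every state and every move system,
\[
\partial P\le0,\qquad \partial Y\le-R,\qquad \partial^+P\le P,\qquad \partial^+Y\le 2P .
\]
\end{lemma}

If no set $Z(h)$ is split, then also $\partial K\le0$. Drawing moves in proportion to their weights until $A=\emptyset$ therefore gives $\E|S|\le k+2$ and $\E\,\cost(S)\le\rho\,\LP$. Up to the additive $2$, this is a Lagrangian Multiplier Preserving (LMP) guarantee in the sense of~\cite{B1}.

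We begin the proof with the geometry. Let $U$ be a finite nonempty family of vectors. Call a distribution $\pi$ on $U$ \emph{balanced} if it minimizes $\E_{q\sim\pi}|q|^2+0.3\,|\E_{q\sim\pi}q|^2$. Such a distribution exists by compactness. It is used only in the analysis.

\begin{lemma}\label{lem:geo}
Let $\pi$ be balanced on $U$, let $p\in U$, and let $x$ be any vector. Write $\ell_\alpha(q)=|q-x|^2-\alpha|x|^2$. Then
\begin{align}
\E_{q\sim\pi}\,\ell_{2.75}(q)^+&\le \ell_{2.75}(p)^++0.13|x|^2-0.4\ip xp+1.01|p|^2,\label{eq:geo2}\\
\E_{q\sim\pi}\,\ell_{2.56}(q)^+&\le 0.25|x|^2-0.7\ip xp+1.24|p|^2.\label{eq:geo1}
\end{align}
\end{lemma}

\begin{proof}
Let $\ell=\ell_\alpha$, $\mu=\E q$, $V=\E|q-\mu|^2$, $o=-0.3\mu$, and $y=\mu-o=1.3\mu$.

\emph{An empty sphere.} The derivative of the objective with respect to the probability of $q$ is $|q|^2+0.6\ip q\mu=|q-o|^2-|o|^2$. By optimality, $|q-o|$ takes one value $r$ on the support of $\pi$, and $|p-o|\ge r$. Hence
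\begin{equation}\label{eq:V}
V=r^2-|y|^2\le|p|^2+0.6\ip p\mu-1.6|\mu|^2 .
\end{equation}
Expanding $|q-x|^2$ around $o$, and using $\E\,\ell(q)=\ell(\mu)+V$, we see that on the support
\[
\ell(q)=\ell(\mu)+V-2\ip{q-\mu}{x-o}.
\]
Let $I$ be the indicator of $\ell(q)>0$, let $w=\E I$, and let $g=\E[I(q-\mu)]$. Then
\begin{equation}\label{eq:exact}
\E\,\ell(q)^+=w\,\ell(\mu)+wV-2\ip g{x-o}.
\end{equation}

\emph{Eliminating $g$.} The vectors $\E[I(q-o)]=wy+g$ and $\E[(1-I)(q-o)]=(1-w)y-g$ have norms at most $wr$ and $(1-w)r$. Squaring gives
\[
|g|^2+2w\ip gy\le w^2V,\qquad |g|^2-2(1-w)\ip gy\le(1-w)^2V .
\]
Suppose that $0\le s\le1-w$, $\omega>0$ and $\lambda\ge w$ satisfy
\begin{equation}\label{eq:Gamma}
\Gamma:=\omega(\lambda-w)-w(1-w)-s(1-2w)\ge0 .
\end{equation}
Adding the two inequalities with weights $1-w-s$ and $w+s$ yields
\[
|g|^2-2s\ip gy\le\bigl(w(1-w)+s(1-2w)\bigr)V\le\omega(\lambda-w)V .
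\]
Put $\nu=0.3\omega-1.3s$, so that $\omega(x-o)-sy=\omega x+\nu\mu$. Expanding $|g+\omega(x-o)-sy|^2\ge0$ now gives $-2\ip g{x-o}\le(\lambda-w)V+|\omega x+\nu\mu|^2/\omega$. With~\eqref{eq:V} and~\eqref{eq:exact}, we obtain
\begin{equation}\label{eq:upper}
\E\,\ell(q)^+\le w\,\ell(\mu)+\lambda\bigl(|p|^2+0.6\ip p\mu-1.6|\mu|^2\bigr)+\frac{|\omega x+\nu\mu|^2}{\omega}.
\end{equation}
If $w\in\{0,1\}$ then $g=0$, so~\eqref{eq:upper} also holds with $\omega=s=0$, reading $0/0$ as $0$.

\emph{A matrix inequality.} Subtract the right side of~\eqref{eq:upper} from
\[
\theta\,\ell(p)+\beta_1|x|^2-2\beta_2\ip xp+\beta_3|p|^2 .
\]
The result is the quadratic form in the vectors $(x,p,\mu)$ with matrix
\begin{equation}\label{eq:M}
M=\begin{pmatrix}
(\alpha-1)(w-\theta)+\beta_1-\omega&-\beta_2-\theta&w-\nu\\
-\beta_2-\theta&\beta_3+\theta-\lambda&-0.3\lambda\\
w-\nu&-0.3\lambda&1.6\lambda-w-\nu^2/\omega
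\end{pmatrix}.
\end{equation}
It suffices to find, for every $w\in[0,1]$, parameters $s,\omega,\lambda$ as above and a number $\theta$ such that $M$ is positive semidefinite. For~\eqref{eq:geo2} we need this with $(\alpha,\beta_1,\beta_2,\beta_3)=(2.75,0.13,0.2,1.01)$ and $\theta\in[0,1]$. For~\eqref{eq:geo1} we need it with $(2.56,0.25,0.35,1.24)$ and $\theta=0$. Appendix~\ref{app:cert} gives such parameters as piecewise linear functions of $w$.
\end{proof}

The next definition isolates what we need from the objective.

\begin{defn}\label{def:budget}
A function $B(v,v')$ of two vectors is a \emph{budget} if it has the following two properties.
\begin{itemize}
\item[(B1)] If $\pi$ is balanced on $U$, $p\in U$, and $x$ is any vector, then
\[
\E_{q\sim\pi}\bigl(|q-x|^z-\rho|x|^z\bigr)^+\le B(-x,\,p-x).
\]
\item[(B2)] For all vectors $v_1,\dots,v_n$, we have $\sum_{a,b}B(v_a,v_b)\le\sum_{a,b}(\rho|v_a|^z-|v_b|^z)^+$, where both sums run over all $n^2$ ordered pairs.
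\end{itemize}
\end{defn}

\begin{proposition}\label{prop:means}
A budget exists for $(z,\rho)=(2,11/4)$.
\end{proposition}

\begin{proof}
Substituting $x=-v$ and $p=v'-v$ in~\eqref{eq:geo2} gives (B1) for
\[
B(v,v')=(|v'|^2-\rho|v|^2)^++0.74|v|^2+1.01|v'|^2-1.62\ip v{v'} .
\]
Since $t^+-(-t)^+=t$, the left side of (B2) minus the right side equals
\[
(1-\rho+0.74+1.01)\,n\sum_a|v_a|^2-1.62\Bigl|\sum_av_a\Bigr|^2=-1.62\Bigl|\sum_av_a\Bigr|^2\le0.\qedhere
\]
\end{proof}

From here to the end of Section~\ref{sec:poly} we use only that a budget exists, that $z\in\{1,2\}$, and that $8/5\le\rho\le11/4$. Define the loss and the gain of client $j$ by
\[
E_j=\frac1{L^2}\sum_{i\in F_j}\sum_{h\in N_j(i)}\bigl(c(j,h)-\rho c(j,i)\bigr)^+,\qquad
G_j=\frac1{L^2}\sum_{i,h\in F_j}\bigl(\rho c(j,i)-c(j,h)\bigr)^+ .
\]

\begin{lemma}\label{lem:lists}
$\sum_jE_j\le\sum_jG_j\le\rho\sum_jD_j$.
\end{lemma}

\begin{proof}
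Consider the choice of the $t$-th entry of $N(i)$. Let $\pi$ be balanced on the vectors $h-i$, where $h$ ranges over the unlisted atoms. Take a client $j$ that occurs in~\eqref{eq:rule}, and let $B_{j,t}$ be the $t$-th smallest of the numbers $B(i-j,h-j)$ with $h\in F_j$. Only $t-1$ atoms are listed, so some unlisted $h\in F_j$ has $B(i-j,h-j)\le B_{j,t}$. By (B1) with $x=j-i$ and $p=h-i$, the term of $j$ in~\eqref{eq:rule} has expectation at most $B_{j,t}$ under $\pi$.

Since $\pi$ does not depend on $j$, the minimum of~\eqref{eq:rule} is at most $\sum_jB_{j,t}$. Summing over $t$ and $i$, and then applying (B2) to each client, gives
\[
\sum_jE_j\le\frac1{L^2}\sum_j\sum_{i,h\in F_j}B(i-j,h-j)\le\sum_jG_j .
\]
Finally, $G_j\le\rho m_jD_j\le\rho D_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Fix a client $j$. Write $c_i=c(j,i)$ and drop the subscript from $b_j,m_j,u_j,D_j$. A move $(h,Z)$ changes $b$ to $b'=\min(b,c_h)$. Give each $i\in F_j$ the nonnegative charge
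\[
r_i=\begin{cases}
0&\text{if }i\notin Z,\\
(c_h-\rho c_i)^+&\text{if }i\in Z\text{ and }h\in N_j(i),\\
b-\rho c_i&\text{if }i\in Z\text{ and }h\notin N_j(i).
\end{cases}
\]
Every atom that leaves $F_j$, whether it is deleted or not, satisfies $b'\le\rho c_i+r_i$. For a fixed $i$, the second case occurs in exactly one move for each $h\in N_j(i)$, so the third case has total weight $u$. Hence the weighted sum of $\frac1L\sum_{i\in F_j}r_i$ over all moves is
\[
W_j=E_j+u(mb-\rho D).
\]
By Lemma~\ref{lem:lists}, $\sum_jW_j\le P$.

\emph{The potential $P$.} View $P_j$ as an average over $F^0_j$. The terms outside $F_j$ change from $b$ to $b'$. The term of $i\in F_j$ is $\rho c_i$. It becomes $c_h$ if $c_h<\rho c_i$, and at most $\rho c_i+r_i$ otherwise. Thus
\[
\Delta P_j\le u(b'-b)-\frac1L\sum_{i\in F_j}(\rho c_i-c_h)^++\frac1L\sum_{i\in F_j}r_i .
\]
The first two terms are nonpositive, so $\partial^+P\le\sum_jW_j\le P$. Now keep these two terms in just one move for each $h\in F_j$, and use $b'\le c_h$. This gives
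\[
\partial P_j\le u(D-mb)-G_j+W_j\le E_j-G_j ,
\]
and $\partial P\le0$ follows from Lemma~\ref{lem:lists}.

\emph{The potential $Y$.} If the set $X$ leaves $F_j$, then $1-m^2$ grows by at most $2m|X|/L$. Since $X\supseteq F_j\cap Z$ and $13\ge2\rho$,
\[
\Delta Y_j\le(1-m^2)(b'-b)+\frac{2m}L\sum_{i\in F_j}r_i-\frac{13-2\rho}L\sum_{i\in F_j\cap Z}c_i .
\]
Only the middle term can be positive, so $\partial^+Y\le2P$. Summing as before,
\begin{align*}
\partial Y_j&\le(1-m^2)(D-mb)+2mW_j-(13-2\rho)D\\
&\le-mu^2b+2E_j-(12-2\rho)D,
\end{align*}
because $2m^2u-m(1-m^2)=-mu^2$. Lemma~\ref{lem:lists} and $12-4\rho\ge1$ give $\partial Y\le-R$.
\end{proof}

\section{Polynomial-time Approximation Algorithm for Euclidean $k$-means}\label{sec:poly}

\subsection{The algorithm and setup}

Let $0<\eps\le1/100$, $J=\lceil256/\eps^2\rceil$ and $\eta=J^{-2}$. Define
\[
\Phi=P+\eps Y,\qquad \Psi=\Phi+\eps\,\LP\cdot e^{\eta(K-k-2)} .
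\]
The initial state has $\Psi\le(1+9\eps)\rho\,\LP+\eps\,\LP\le(\rho+26\eps)\LP\le4\,\LP$. Starting there, the algorithm repeats the following steps while $R>\eps\,\LP$.
\begin{enumerate}
\item Build the lists $N(i)$ of Section~\ref{sec:lists}.
\item Form a move system. Leave $Z(h)$ whole if $|Z(h)|\le2JL$, and otherwise split it into parts with sizes in $[JL,2JL]$.
\item Perform the move of this system that leads to the smallest value of $\Psi$.
\end{enumerate}
It then applies Lemma~\ref{lem:finish} below to the final state.

\subsection{Additional preliminaries}

A constant number of extra centers can be removed by a known reduction.

\begin{lemma}[{\cite{LS16}, \cite[Lemma 5.2]{CEMN}}]\label{lem:reduce}
Let $\alpha>1$ and $C$ be constants. Suppose that a polynomial-time algorithm for Euclidean $k$-means (respectively, $k$-median) always returns at most $k+C$ facilities, of cost at most $\alpha\,\OPT_k$. Then for every fixed $\eps>0$ the problem has a polynomial-time $(\alpha+\eps)$-approximation that opens at most $k$ facilities.
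\end{lemma}

Li and Svensson treat $k$-median, and the appendix of~\cite{B1} extends their proof to all powers of the distance. These reductions only lower $k$ or discard facilities, so the instances they create remain Euclidean.

\begin{lemma}\label{lem:finish}
From any state $(S,A)$ one can compute in polynomial time a set $S'\supseteq S$ with $|S'|\le K+2$ and $\cost(S')\le P+1445R$.
\end{lemma}

\begin{proof}
Call a client $j$ \emph{heavy} if $m_j>3/4$. Any other client pays at most $b_j\le u_jb_j+16m_ju_j^2b_j$.

For a heavy $j$, let $r_j$ be the least radius within which $j$ has more than $L/2$ atoms of $F_j$. At least $L/4$ atoms of $F_j$ are at distance at least $r_j$, so $r_j^z\le4D_j$. Scan the heavy clients in order of increasing $r_j$, and make $j$ a \emph{leader} if no earlier leader is within $2r_j$. Distinct leaders $a,a'$ satisfy $d(a,a')>2\max(r_a,r_{a'})$. Assign each atom of $A$ to a nearest leader. Let $\hat y_a$ be the mass assigned to $a$, capped at $1$. Then $\hat y_a>1/2$.

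Repeatedly pair the two closest unpaired leaders. Lay half-open intervals of lengths $\hat y_a$ end to end on the real line, with partners adjacent. Choose $\xi\in[0,1)$ uniformly. Select the leaders whose intervals meet $\xi+\mathbb Z$, and also the unpaired leader if there is one. Each $a$ is selected with probability at least $\hat y_a$, each pair has a selected member, and at most $|A|/L+2$ leaders are selected. Form $S'$ by adding to $S$ the facility nearest to each selected leader $a$. This facility is within $r_a$ of $a$.

Fix a heavy $j$, and a leader $a$ with $r_a\le r_j$ and $d(j,a)\le2r_j$. For $r\ge r_j$, let $T$ be the set of atoms of $F_j$ within $r$ of $j$. We claim that
\begin{equation}\label{eq:tail}
\Pr[d(j,S')>17r]\le1-\frac{|T|}L=u_j+\frac{|\{i\in F_j:d(j,i)>r\}|}L .
\end{equation}
If all of $T$ is assigned to $a$, then $a$ is selected with probability at least $|T|/L$, and in that event $d(j,S')\le3r$. Otherwise an atom within $3r$ of $a$ is assigned to another leader $a'$, so $d(a,a')\le6r$. Whichever of $a,a'$ is paired first has its partner within $6r$. A selected member $a''$ of that pair has $d(a,a'')\le12r$ and $r_{a''}\le3r$, so $d(j,S')\le17r$ always. This proves~\eqref{eq:tail}.

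Integrating~\eqref{eq:tail}, and using $c(j,S')\le b_j$, gives
\[
\E\,c(j,S')\le u_jb_j+17^z(r_j^z+D_j)\le u_jb_j+1445D_j .
\]
So $\E\,\cost(S')\le P+1445R$. As $\xi$ varies, only $O(|\cD|)$ sets $S'$ occur, and we return the cheapest.
\end{proof}

\subsection{Analysis}

\begin{lemma}\label{lem:progress}
If $\Psi\le4\,\LP$ and $R>\eps\,\LP$, then some move of the system decreases $\Psi$ by $\Omega(\eps^2\LP/|A^0|^2)$.
\end{lemma}

\begin{proof}
For a move $(h,Z)$ let $\delta=\mathbf 1[h\ne\bot]-|Z|/L$, so that $\Delta K\le\delta$. For each $h\in A$, call all but one of the moves that open $h$ \emph{extra}. Let $\tilde\delta=\delta-1$ for extra moves and $\tilde\delta=\delta$ for the others. The weighted sum of $\tilde\delta$ is $|A|/L-|A|/L=0$.

Multiply the weight of each move by
\[
\gamma=\frac{\eta\tilde\delta}{e^{\eta\delta}-1},
\]
with $\gamma=1$ when $\delta=0$. Extra moves have $\delta\le1-J$, so for them $1\le\tilde\delta/\delta\le J/(J-1)$. All moves have $|\eta\delta|\le2/J$, and $|t/(e^t-1)-1|\le|t|$ for $0<|t|\le1$. Hence $|\gamma-1|\le\tau:=4/J$.

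Under the new weights the sum of $e^{\eta\delta}-1$ is zero, so the exponential term of $\Psi$ has nonpositive total change. By Lemma~\ref{lem:main}, $\partial\Phi\le-\eps R$ and $\partial^+\Phi\le2P\le8\,\LP$. The total change of $\Psi$ under the new weights is therefore at most
\[
(1-\tau)\,\partial\Phi+2\tau\,\partial^+\Phi\le-\frac{\eps^2}2\LP+\frac{64}J\LP\le-\frac{\eps^2}4\LP .
\]
There are $O(|A^0|^2)$ moves, and each new weight lies in $[0,2]$.
\end{proof}

\begin{theorem}\label{thm:pseudo}
The algorithm is deterministic, runs in polynomial time, and returns $k+O(\eps^{-4}\log(1/\eps))$ facilities of cost at most $(\rho+O(\eps))\,\LP$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:progress}, $\Psi$ decreases in every iteration, and there are $O(|A^0|^2/\eps^2)$ iterations. The margin in that lemma also shows that it suffices to evaluate~\eqref{eq:rule} and $\Psi$ to polynomially many bits. In the final state, $R\le\eps\,\LP$ and $P\le\Psi\le(\rho+26\eps)\LP$. Moreover $\eps e^{\eta(K-k-2)}\le4$, that is, $K\le k+2+J^2\ln(4/\eps)$. Now apply Lemma~\ref{lem:finish}.
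\end{proof}

Theorem~\ref{thm:pseudo} and Lemma~\ref{lem:reduce} prove Theorem~\ref{thm:main} for $k$-means, after rescaling $\eps$.

\section{Improved Approximation Algorithm for $k$-median}\label{sec:median}

The algorithm for $k$-median is the same, and only Proposition~\ref{prop:means} has to be replaced.

\begin{proposition}
A budget exists for $(z,\rho)=(1,8/5)$.
\end{proposition}

\begin{proof}
Put $v=-x$, $v'=p-x$, $s=|v|$ and $t=|v'|$. Let $X=\max(|q-x|,\rho s)$, where $q\sim\pi$. Since $\rho^2=2.56$, inequality~\eqref{eq:geo1} says that
\[
\E X^2\le3.35s^2+1.24t^2-1.78\ip v{v'} .
\]
If $s=t=0$, then $X=0$ and we set $B(0,0)=0$. Otherwise we use $X\le X^2/(2T)+T/2$ with $T=1.1(s+t)$. As $(|q-x|-\rho s)^+=X-\rho s$, this gives (B1) for
\[
B(v,v')=\frac{3.35s^2+1.24t^2-1.78\ip v{v'}}{2.2(s+t)}+0.55(s+t)-1.6s .
\]

In (B2) the inner products contribute a nonpositive amount. Indeed, summing over the nonzero vectors,
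\[
\sum_{a,b}\frac{\ip{v_a}{v_b}}{|v_a|+|v_b|}=\int_0^\infty\Bigl|\sum_ae^{-r|v_a|}v_a\Bigr|^2dr\ge0 .
\]
After adding the terms $(a,b)$ and $(b,a)$, it remains to show that
\[
\frac{4.59(s^2+t^2)}{2.2(s+t)}-0.5(s+t)\le(1.6s-t)^++(1.6t-s)^+ .
\]
Scale so that $s+t=1$, and let $\zeta=|s-t|\in[0,1]$. The left side is the convex function $\frac{459}{440}(1+\zeta^2)-\frac12$. The right side is at least $\max(0.6,\ 0.3+1.3\zeta)$, which is linear on each side of $\zeta=3/13$. So it suffices to check $\zeta=0,\ 3/13,\ 1$. There the left side is below $0.544,\ 0.599,\ 1.587$, and the right side is at least $0.6,\ 0.6,\ 1.6$.
\end{proof}

Hence Lemma~\ref{lem:main} and Theorem~\ref{thm:pseudo} hold for $k$-median with $\rho=8/5$. With Lemma~\ref{lem:reduce}, this completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Parameters for the Geometric Lemma}\label{app:cert}

Rows 1--5 below are for~\eqref{eq:geo2}, and rows 6--10 are for~\eqref{eq:geo1}. For a value of $w$ between two consecutive rows, interpolate $(s,\omega,\lambda,\theta)$ linearly. All entries are exact. The column $\Gamma$ is the quantity in~\eqref{eq:Gamma}, and
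\[
\kappa=\Delta\omega\,(\Delta\lambda-\Delta w)+(\Delta w)^2+2\,\Delta s\,\Delta w,
\]
where $\Delta$ now denotes the change from a row to the next.
\[
\begin{array}{r|lllll|ll}
 &w&s&\omega&\lambda&\theta&\Gamma&\kappa\\\hline
1&0&0&0&0.66&0&0&0.0068\\
2&0.5&0&0.76&0.84&0&0.0084&0.0404\\
3&0.6&0.15&0.75&0.9&0&0.015&0.051\\
4&0.8&0.12&0.52&1&0.11&0.016&0.034\\
5&1&0&0.1&1.1&0.25&0.01&\\\hline
6&0&0&0&0.7&0&0&0.0075\\
7&0.35&0&0.5&0.82&0&0.0075&0.0445\\
8&0.6&0&0.7&0.98&0&0.026&0.144\\
9&0.8&0.2&0.4&1.1&0&0.08&0.06\\
10&1&0&0&1.05&0&0&
\end{array}
\]
The conditions $0\le s\le1-w$, $\lambda\ge w$ and $0\le\theta\le1$ hold in each row, and hence between rows. Also $\omega>0$ whenever $0<w<1$.

Let $\Gamma_0,\Gamma_1$ be the values of $\Gamma$ in two consecutive rows. In all eight cases the table shows that $\kappa\le(\sqrt{\Gamma_0}+\sqrt{\Gamma_1})^2$. At a fraction $t$ of the way from the first row to the second, we therefore have
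\[
\Gamma=(1-t)\Gamma_0+t\,\Gamma_1-t(1-t)\kappa\ge\bigl((1-t)\sqrt{\Gamma_0}-t\sqrt{\Gamma_1}\bigr)^2\ge0 .
\]
So~\eqref{eq:Gamma} holds for every $w$.

The next table gives the matrix~\eqref{eq:M} in each row. The last column is rounded down, and the others are exact.
\[
\begin{array}{r|llllll|lr}
 &M_{11}&M_{22}&M_{33}&M_{12}&M_{13}&M_{23}&M_{11}M_{22}-M_{12}^2&10^5\det M\\\hline
1&0.13&0.35&1.056&-0.2&0&-0.198&0.0055&71\\
2&0.245&0.17&0.7756&-0.2&0.272&-0.252&0.00165&56\\
3&0.43&0.11&0.8388&-0.2&0.57&-0.27&0.0073&59\\
4&0.8175&0.12&0.8&-0.31&0.8&-0.3&0.002&2\\
5&1.3425&0.16&0.751&-0.45&0.97&-0.33&0.0123&58\\\hline
6&0.25&0.54&1.12&-0.35&0&-0.21&0.0125&297\\
7&0.296&0.42&0.917&-0.35&0.2&-0.246&0.00182&139\\
8&0.486&0.26&0.905&-0.35&0.39&-0.294&0.00386&220\\
9&1.098&0.14&0.911&-0.35&0.94&-0.33&0.03122&230\\
10&1.81&0.19&0.68&-0.35&1&-0.315&0.2214&145
\end{array}
\]
All leading principal minors are positive, so these ten matrices are positive definite. The entries of $M$ are affine in the parameters, except for the diagonal term $-\nu^2/\omega$, which is concave. Between two rows, $M$ is thus a convex combination of their matrices plus a nonnegative diagonal matrix. So $M$ is positive semidefinite for every $w$, which completes the proof of Lemma~\ref{lem:geo}.

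\section{Limit of the Standard LP}\label{app:gap}

We prove Theorem~\ref{thm:gap}. We may assume that $1/\eps$ is an integer. Choose, in this order, a small $\sigma\le\eps$, a large integer $r$, and a large multiple $q$ of $2/\eps$. Put $N=\eps q^{r-1}$ and $\Delta=\eps r$. The constants in $O(\cdot)$ are absolute.

\paragraph{The instance.}
Draw $x_1,\dots,x_N$ independently and uniformly from $[q]^r$. Two strings are \emph{adjacent}, written $\sim$, if they differ in exactly one coordinate. Their \emph{line} consists of the $q$ strings that agree with them in all other coordinates. An adjacent pair of samples is \emph{clean} if no third sample lies on its line.

Map each string to $\sqrt2$ times its indicator vector in $\mathbb R^{rq}$, so that squared distance is four times Hamming distance. Put a facility at each sample and a client at the midpoint of each clean pair, and let $k=N/2$. A client is at distance $1$ from its two endpoints. Taking $y\equiv1/2$ shows that $\LP$ is at most the number of clients.

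The Hamming distances from any other sample to the two endpoints add up to at least $3$. By the parallelogram law, its squared distance to the client is at least $5$. It therefore suffices to show that, in expectation over $S$, a $1/4-O(\eps)$ fraction of the clients have both endpoints closed. The two ratios are then $1+(5-1)/4=2$ and $1+(\sqrt5-1)/4=(3+\sqrt5)/4$, up to $O(\eps)$.

For $f\in[0,1]^N$ let
\[
H(f)=\sum_{\{a,b\}:\,x_a\sim x_b}f_af_b-\frac\Delta2\sum_af_a ,
\]
and let $H_0(f)\le H(f)$ be the same expression with clean pairs only. Let $\clip$ denote projection onto $[0,1]$. For $T\subseteq[N]$ define
\[
h_T(x)=\clip\left(\frac{\Delta/2-\sigma^{-1}|\{b\in T:x_b\sim x\}|}{2\eps\Delta}\right),\qquad f^T_a=h_T(x_a).
\]

\paragraph{Properties of the sample.}
With positive probability, all of the following hold.
\begin{enumerate}
\item At most $2\eps\Delta N$ adjacent pairs are not clean, and $\sum_a\deg(a)^2\le8\Delta^2N$, where $\deg(a)$ counts the samples adjacent to $x_a$.
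\item There are at most $(1/2+\eps)\Delta N$ clean pairs.
\item $H_0(f^T)\ge-(1/8+O(\eps))\Delta N$ for every $T$ with $|T|\le3\sigma N$.
\end{enumerate}
Each degree is binomial, with a mean that is at most $\Delta$ and tends to $\Delta$ as $q\to\infty$. An adjacent pair fails to be clean with probability at most $Nq^{1-r}=\eps$. By Markov's inequality, property 1 holds with probability at least $1/2$.

For property 3, fix $T$ and condition on the samples in $T$. This fixes $h_T$; let $\mu$ be its mean on $[q]^r$. Averaging over lines and using convexity, a uniformly random adjacent pair has $\E[h_T(x)h_T(x')]\ge\mu^2-1/(q-1)$. An adjacent pair outside $T$ lies on a uniformly random line, so it is still clean with probability at least $1-\eps$. Therefore
\[
\E H_0(f^T)\ge(\mu^2-\mu-O(\eps))\,\Delta N/2\ge-(1/8+O(\eps))\Delta N .
\]
Each line carries at most one clean pair, so changing one sample outside $T$ changes $H_0(f^T)$ by at most $3r$. By McDiarmid's inequality, $H_0(f^T)$ falls $\eps\Delta N$ below its mean with probability at most $\exp(-2\eps^4N/9)$. There are $\exp(O(\sigma\log(1/\sigma))N)$ sets $T$. So for small $\sigma$, property 3 fails with probability $o(1)$ as $q\to\infty$. Property 2 follows from McDiarmid's inequality in the same way. Fix a sample with all three properties.

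\paragraph{A lower bound on $H$.}
Let $f$ minimize $H(f)+\eps\Delta|f|^2$ over $[0,1]^N$. Optimality in each coordinate gives
\[
f_a=\clip\left(\frac{\Delta/2-\sum_{b:\,x_b\sim x_a}f_b}{2\eps\Delta}\right).
\]
Put each $b$ into $T$ independently with probability $\sigma f_b$. Since $\clip$ is $1$-Lipschitz, we have $\E(f_a-f_a^T)^2\le\deg(a)/(4\eps^2\Delta^2\sigma)$. By property 1, $\E|f-f^T|^2\le N/(\eps^2\sigma\Delta)$. For large $r$, Markov's inequality thus gives a set $T$ with $|T|\le3\sigma N$ and $|f-f^T|\le\eps\sqrt N$. By Cauchy--Schwarz and property 1,
\[
|H(f)-H(f^T)|\le\sum_a(\deg(a)+\Delta)\,|f_a-f^T_a|\le4\eps\Delta N .
\]
Together with property 3, this shows that $\min H\ge H(f)-\eps\Delta N\ge-(1/8+O(\eps))\Delta N$.

Apply this bound to the indicator vector of the facilities outside $S$, and discard the pairs that are not clean. The number of clients with both endpoints closed is at least
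\[
\frac\Delta2(N-|S|)-(1/8+O(\eps))\Delta N .
\]
If $\E|S|\le(1+\eps)N/2$, this has expectation at least $(1/8-O(\eps))\Delta N$. By property 2, that is at least a $1/4-O(\eps)$ fraction of the clients.\qed

\end{document}
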